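# Linear $A_p$ bounds and a subquadratic $A_2$ bound for the Carleson operator

Claude

*Autonomous unpublished manuscript*

## 1. Results

Let $H$ be the Hilbert transform and $e_\xi(x)=e^{2\pi i\xi x}$. The Carleson operator is
$$\mathcal Cf=\sup_{\xi\in\mathbb R}|H(e_\xi f)|.$$
In the lacunary operator $\mathcal C_{lac}$, the frequency $\xi\ne0$ is restricted to a set with boundedly many points in each $\{2^k\le|\xi|<2^{k+1}\}$. The Walsh–Carleson operator $\mathcal W$ is the maximal Walsh–Fourier partial sum on $[0,1)$. We regard it as an operator on $\mathbb R$ by restriction.

### Previous results

Di Plinio and Lerner [DL, Theorem 1.1(ii)] proved that a maximally modulated Calderón–Zygmund operator $T$ with weak $(r,r)$ norms $O(\psi(r'))$, $1<r\le2$, satisfies
$$\|T\|_{L^p(w)}\lesssim\psi\big(c[w]_{A_p}^{1/(p-1)}\big)\,[w]_{A_p}^{\max(1,\frac1{p-1})}.\tag{1.1}$$
For its three applications, the best bounds I know of are
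$$\|\mathcal C\|_{L^p(w)},\ \|\mathcal W\|_{L^p(w)}\lesssim[w]_{A_p}^{\frac{\max(p,2)}{p-1}},\qquad
\|\mathcal C_{lac}\|_{L^p(w)}\lesssim[w]_{A_p}^{\max(1,\frac1{p-1})}\log(e+[w]_{A_p}).\tag{1.2}$$
The bounds for $\mathcal W$ and $\mathcal C_{lac}$ are in [DL]. The bound for $\mathcal C$ is due to Di Plinio and Fragkos [DF, Corollary B.2], who removed a double logarithm from [DL]. None of these bounds is linear for any $p$.

### New results

**Theorem 1.** Let $T=\mathcal C$ or $T=\mathcal W$.

(a) For $2\le p<\infty$ and $K=e+[w]_{A_p}$,
$$\|T\|_{L^p(w)}\le C_p\Big(K+K^{\frac1p+\frac1{p-1}}(\log K)^{1+\frac3p}\Big).$$
In particular,
$$\|T\|_{L^p(w)}\le C_p[w]_{A_p}\qquad\text{for all } p>\tfrac{3+\sqrt5}{2}.$$

(b) For $1<p\le2$ and $Y=p'[w]_{A_p}^{1/(p-1)}$, with an absolute constant $C$,
$$\|T\|_{L^p(w)}\le C\,Y^{3/2}(\log Y)^{5/2}.$$

**Theorem 2.** For all $1<p<\infty$,
$$\|\mathcal C_{lac}\|_{L^p(w)}\lesssim[w]_{A_p}^{\max(1,\frac1{p-1})}.$$

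**Theorem 3.** Let $\mathcal F$ be a countable family of continuous real functions. Suppose there are $C,\gamma>0$ such that every difference $\vartheta$ of two members satisfies, for all intervals $I'\subset I$,
$$\Big|\frac1{|I|}\int_Ie^{2\pi i\vartheta}\Big|\le C(\operatorname{osc}_I\vartheta)^{-\gamma},\qquad
\operatorname{osc}_{I'}\vartheta\le C\Big(\frac{|I'|}{|I|}\Big)^\gamma\operatorname{osc}_I\vartheta .$$
Then for $p\ge2$ and $K=e+[w]_{A_p}$, the operator $f\mapsto\sup_{\phi\in\mathcal F}|H(e^{2\pi i\phi}f)|$ has norm $\lesssim K+K^{2/(p-1)}\log K$ on $L^p(w)$. This is linear for $p>3$.

By the van der Corput and Markov inequalities, Theorem 3 covers the polynomial Carleson operator of Lie [L2]; see also Zorin-Kranich [Z].

Theorem 1 lowers the exponent in (1.2) for every $p$. Its linear bound for $\mathcal C$ and the bound of Theorem 2 are optimal, because they are already optimal for $H$ [B]. Theorem 1(b) also disproves the expectation in the last section of [DL] that the exponent $2/(p-1)$ and the unweighted growth $(p-1)^{-2}$ are sharp.

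I do not determine the best exponent for $\mathcal C$ when $p<(3+\sqrt5)/2$, and I do not treat arbitrary kernels or arbitrary modulations. The 2026 preprint [O] announces almost everywhere convergence in $L\log L$. I know it only through its citation in arXiv:2612.06220, and I claim no priority over it in the case $w=1$. Even the conjectural strong bound $\|\mathcal C\|_{L^r}\lesssim r'$ for $r\le2$, inserted in (1.1), would give only (1.2).

### Method

Petermichl's shift turns the problem into one about the martingales $\langle fe_\xi\rangle_I$. Section 3 shows that few frequencies matter. Section 4 bounds the jumps of all these martingales simultaneously. Section 5 combines the two by a union bound taken with respect to $w$. The Carleson–Hunt theorem is not used.

Selecting large local Fourier coefficients and changing frequency are ideas of Carleson [C]. Entropy, exponential models and Bohr sets come from the theory of the large spectrum (Chang [Ch], Lee [Le]). Lie [L1] anticipated a role for additive combinatorics here. The sub-Gaussian good-$\lambda$ argument is in the spirit of [CWW].

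## 2. Preliminaries

Write $f(I)=\int_If$, $\langle f\rangle_I=f(I)/|I|$ and $\sigma=w^{-1/(p-1)}$. Let $h_I=1_{I^+}-1_{I^-}$, where $I^\pm$ are the halves of $I$. Let $M$ be the Hardy–Littlewood maximal operator and $M_rf=(M|f|^r)^{1/r}$. Let $M^v$ be the dyadic maximal operator for the measure $v\,dx$. It is bounded on $L^p(v)$ uniformly in $v$.

We use the following known results.

**(A)** [B, HPR] We have $\|M\|_{L^p(w)}\le Cp'[w]_{A_p}^{1/(p-1)}$. Also $[w]_{A_{p-\varepsilon}}\le C_p[w]_{A_p}$ for $0<\varepsilon\le c_p[w]_{A_p}^{-1/(p-1)}$.

**(B)** [HPR] We have $\int_IM(w1_I)\le C[w]_{A_p}w(I)$. For $E\subset I$, we have $w(E)\le2(|E|/|I|)^{c/[w]_{A_p}}w(I)$.

**(C)** [CMP] Suppose a dyadic family $\mathcal Q$ is sparse, meaning that its members $Q$ have disjoint subsets of measure at least $|Q|/2$. Then $f\mapsto\sum_{Q\in\mathcal Q}\langle f\rangle_Q1_Q$ has norm at most $C_p[w]_{A_p}^{\max(1,1/(p-1))}$ on $L^p(w)$.

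**(D)** [D, Theorem 3.1], combined with (A). Suppose $\|T\|_{L^2(v)}\le\Theta([v]_{A_2})$ for all $v\in A_2$, with $\Theta$ increasing. Then
$$\|T\|_{L^p(w)}\le C\Theta\big(Cp'[w]_{A_p}^{1/(p-1)}\big)\quad(p<2),\qquad \|T\|_{L^p(w)}\le C\Theta\big(C_p[w]_{A_p}\big)\quad(p>2).$$

**(E)** [P, Hy] The Hilbert transform is a constant multiple of an average, over translated and dilated dyadic grids, of the shifts
$$F\mapsto\sum_I\langle Fh_I\rangle_I\,(h_{I^+}-h_{I^-}).$$
For $F\in L^2$ the average converges in $L^2$ and almost everywhere.

By (D), Theorem 1(b) follows from the case $p=2$ of Theorem 1(a).

### The finite model

Fix an interval $I_0$, an integer $N$ and a finite set $\Xi$ of frequencies. Let $\mathcal D$ consist of the dyadic subintervals of $I_0$ of generations $0,\dots,N+1$. Let $I_j=I_j(x)$ be the interval of generation $j$ containing $x$, and let $h_j=h_{I_j}(x)$. Put
$$X_n(F)=\sum_{j=1}^n\big(\langle F\rangle_{I_j}-\langle F\rangle_{I_{j-1}}\big)h_j .$$
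This is the shift in (E), restricted to generations $0,\dots,n-1$.

By (E), Minkowski's inequality, Fatou's lemma and density, it suffices to bound $f\mapsto\max_{\xi\in\Xi}|X_N(fe_\xi)|$ uniformly in $I_0,N,\Xi$. By sublinearity and approximation we may assume that $f$ lies between two positive constants on $I_0$ and vanishes elsewhere. Set
$$F_j^\xi=\langle fe_\xi\rangle_{I_j},\qquad d_j^\xi=\langle fe_\xi h_{I_j}\rangle_{I_j},\qquad D_j^\xi=F_j^\xi-F_{j-1}^\xi=d_{j-1}^\xi h_{j-1}.$$

Suppose $I_0\in\mathcal S\subset\mathcal D$. The *block* of $J\in\mathcal S$ consists of those $I\in\mathcal D$ for which $J$ is the smallest member of $\mathcal S$ containing $I$. A family of index pairs $i<j$ is *non-overlapping* if the open real intervals $(i,j)$ are disjoint.

Define $\operatorname{ent}(I)=f(I)^{-1}\int_If\log(f/\langle f\rangle_I)$. Stein's $L\log L$ inequality [S] and Jensen's inequality give
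$$f(I)\operatorname{ent}(I)\lesssim\int_IMf,\qquad \operatorname{ent}(I)\le r'\log\frac{\langle f^r\rangle_I^{1/r}}{\langle f\rangle_I}.\tag{2.1}$$
Finally, for $x_J,y_J\ge0$, integration over level sets gives
$$\sum_{J\subset R}x_J\le\int_R\phi\ \text{ for all }R\in\mathcal D\quad\Longrightarrow\quad\sum_Jx_Jy_J\le\int\phi\,\sup_Jy_J1_J.\tag{2.2}$$

## 3. Few frequencies have large coefficients

Fix $1<r\le2$. Call $I\in\mathcal D$ *good* if $\langle f^r\rangle_{I'}\le1$ for all $I'\in\mathcal D$ containing $I$.

**Lemma 4.** Let $R\in\mathcal D$ and $0<\eta\le1/2$. There are an integer $A=A_\eta$ with $\log A\lesssim r'\log(1/\eta)$ and a set $\mathcal P_\eta$ of pairs $(J,\lambda)\in\mathcal D\times\Xi$, with $J\subset R$, such that:

1. $\sum_{(J,\lambda)\in\mathcal P_\eta,\ J\subset I}|J|\le A|I|$ for every $I\in\mathcal D$.
2. If $I\subset R$ is good, $\xi\in\Xi$ and $|\langle fe_\xi\rangle_I|>\eta$, then some $(J,\lambda)\in\mathcal P_\eta$ has $I\subset J$ and $|\xi-\lambda||I|\le A$.

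*Proof.* Put $B=(2/\eta)^{1/(r-1)}$, $g=f1_{\{f\le B\}}$ and $A=\lceil16B^2/\eta^2\rceil$. On a good interval, $\langle f-g\rangle_I\le B^{1-r}=\eta/2$.

Go through the pairs $(I,\xi)$ with $I\subset R$ and $|\langle ge_\xi\rangle_I|>\eta/2$ in order of non-increasing $|I|$. Select a pair unless a previously selected $(J,\lambda)$ has $I\subset J$ and $|\xi-\lambda||I|\le A$. This gives property 2. If $(J',\lambda')$ is selected after $(J,\lambda)$ and $J'\subset J$, then
$$\Big|\int_{J'}e_{\lambda-\lambda'}\Big|\le\frac{|J'|}{\pi A}.\tag{3.1}$$

Fix $I$. The *rank* of a selected pair $(J,\lambda)$ with $J\subset I$ is the number of pairs, selected no later than it, whose intervals contain $J$ and lie in $I$. Pairs of equal rank have disjoint intervals. Each interval of rank $n+1$ lies in one of rank $n$. Let $s_n$ be the total length in rank $n$, with $s_0=|I|$, and let $S=s_{n+1}+\dots+s_{n+A}$.

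Sum over ranks $n+1,\dots,n+A$ to form $\phi=\sum c_{J,\lambda}e_\lambda1_J$, where $|c_{J,\lambda}|=1$ and $c_{J,\lambda}\int_Jge_\lambda>0$. Each term meets at most $A$ earlier terms, so (3.1) gives $\|\phi\|_2^2\le2S$. The support of $\phi$ has measure at most $s_n$. Hence
$$\eta S/2\le\int g\phi\le B\sqrt{2s_nS}.$$
Thus $S\le As_n/2$, and so $s_{n+A}\le s_n/2$. Summing over $n=0,A,2A,\dots$ proves property 1. ∎

## 4. Simultaneous control of jumps

**Proposition 5.** There are absolute constants $\eta_0>0$ and $C_1\ge1/\eta_0$ with the following property. Let $1/\Gamma\le\eta\le\eta_0$ and $q=\lceil6\log_2\Gamma\rceil$. Then there is a family $\mathcal S_\eta\subset\mathcal D$ containing $I_0$ such that
$$\sum_{J\in\mathcal S_\eta,\ J\subset R}f(J)\lesssim\frac{q^2}{\eta^2}\int_RMf\qquad(R\in\mathcal D).\tag{4.1}$$
Moreover, whenever the block of $J\in\mathcal S_\eta$ contains an interval with $\operatorname{ent}\le\Gamma$, the following hold.

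(i) $\frac12\le\langle f\rangle_I/\langle f\rangle_J\le2$ for all $I$ in the block.

(ii) For every $x$ and every $\xi\in\mathbb R$, a non-overlapping family of pairs $i<j$ with $I_i,I_j$ in the block and $|F_j^\xi-F_i^\xi|>C_1\eta\langle f\rangle_J$ has at most $q+1$ members.

*Proof.* Put $\delta=2^{-q}$ and $\kappa=\eta^2/q$.

**Step 1: models.** A *model* is a function, together with a representation,
$$\rho=\exp\Big(c_0+\sum_{i=1}^d\operatorname{Re}(c_ie_{\lambda_i})\Big),\qquad d\ge0,\quad c_0,\lambda_i\in\mathbb R,\quad |c_1|,\dots,|c_d|\le1.$$
Its Bohr set is
$$\mathcal B=\{s\in\mathbb R:\operatorname{dist}(\lambda_is,\mathbb Z)\le\delta\text{ for all }i\}.$$
Let $P(I)$ be the largest size of a subset of $[0,\delta|I|]$ in which no two distinct points differ by an element of $\mathcal B$. It is non-decreasing in $|I|$. Appending one frequency multiplies $P(I)$ by at most $2^q$, as one sees by cutting $\mathbb R/\mathbb Z$ into $2^q$ equal arcs. So appending one frequency raises the complexity
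$$\operatorname{cx}_I(\rho)=\eta^2d+\kappa\log_2P(I)$$
by at most $2\eta^2$. Define
$$E_I(\rho)=\int_I\Big(f\log\frac f\rho-f+\rho\Big),\qquad\Psi(I)=\inf_\rho\big[E_I(\rho)+f(I)\operatorname{cx}_I(\rho)\big].$$
The integrand is nonnegative. The constant model $\rho=\langle f\rangle_I$ shows that $0\le\Psi(I)\le f(I)\operatorname{ent}(I)$.

**Step 2: stopping intervals.** We build a family $\mathcal S^0$, starting with $I_0$. Given $J\in\mathcal S^0$, choose a model $\rho_J$ attaining $\Psi(J)$ to within $\kappa f(J)/2$. The stopping children of $J$ are the maximal $I\subsetneq J$ in $\mathcal D$ with
$$\Psi(I)+\kappa f(I)\le E_I(\rho_J)+f(I)\operatorname{cx}_J(\rho_J).\tag{4.2}$$
Summing over these children gives
$$\sum_I\big(\Psi(I)+\kappa f(I)\big)\le\Psi(J)+\kappa f(J)/2.$$
This telescopes. For $J_0\in\mathcal S^0$, using (2.1),
$$\frac\kappa2\sum_{J\in\mathcal S^0,\ J\subset J_0}f(J)\le\Psi(J_0)+\kappa f(J_0)\lesssim\int_{J_0}Mf.$$
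Summing over the maximal members of $\mathcal S^0$ inside $R$ gives the same bound for any $R\in\mathcal D$.

Let $\mathcal S_\eta$ consist of the members of $\mathcal S^0$ and their descendants in $\mathcal D$ through $q+2$ generations. Descendants of members inside $R$ multiply the sum by at most $q+3$. Descendants of larger members contribute at most $(q+3)f(R)$. This proves (4.1).

**Step 3: consequences of not stopping.** Consider a block as in the statement, with top $J$. We may assume it has more than one element. Let $J_0$ be the smallest member of $\mathcal S^0$ containing $J$, and let $\rho=\rho_{J_0}$. Then $|J|\le\delta|J_0|/4$, and every $I$ in the block satisfies
$$E_I(\rho)+f(I)\operatorname{cx}_{J_0}(\rho)<\Psi(I)+\kappa f(I).\tag{4.3}$$
We draw three conclusions.

First, apply (4.3) to an interval with $\operatorname{ent}\le\Gamma$. We get $\eta^2d\le\Gamma+1$, so $d\delta\le\eta^2$. Therefore
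$$\rho(y+s')=(1+O(\eta^2))\rho(y)\qquad(s'\in\mathcal B,\ y\in\mathbb R).\tag{4.4}$$

Second, use $\rho$ itself in the infimum defining $\Psi(I)$. Then (4.3) gives $P(J_0)<2P(I)$. We claim that
$$\text{for every }|s|\le2|J|\text{ there is }s'\in\mathcal B\text{ with }|s-s'|\le\delta|I|.\tag{4.5}$$
By symmetry take $s\ge0$, and let $Z\subset[0,\delta|I|]$ be extremal for $P(I)$. If (4.5) failed, $Z\cup(Z+s)\subset[0,\delta|J_0|]$ would consist of $2P(I)$ points, no two differing by an element of $\mathcal B$. This contradicts $P(J_0)<2P(I)$.

Third, use $\rho e^{\eta\phi}$ in the infimum, where $\phi=\operatorname{Re}(ce_\xi)$ and $|c|=1$. Since $e^t\le1+t+t^2$ for $|t|\le1$, (4.3) gives
$$\eta\int_I(f-\rho)\phi-\eta^2\rho(I)\le E_I(\rho)-E_I(\rho e^{\eta\phi})\le3\eta^2f(I).$$
The choice $\phi=-1$ gives $\rho(I)\le2f(I)$ when $\eta_0\le1/5$. Hence
$$\sup_\xi|\langle(f-\rho)e_\xi\rangle_I|\le5\eta\langle f\rangle_I.\tag{4.6}$$

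**Step 4: the coefficients of the model.** Put $\bar\rho=\langle\rho\rangle_J$ and $G(U)=\langle\rho e_\xi\rangle_U$. For $I$ in the block and every interval $Z\subset3J$,
$$\rho(Z)\lesssim\bar\rho\,(|Z|+\delta|I|).\tag{4.7}$$
It suffices to check this when $|Z|=\delta|I|$. Cut $J$ into intervals of length $4\delta|I|$. By (4.5), each contains a translate $Z+s'$ with $s'\in\mathcal B$. Now apply (4.4) and sum.

Let $I''$ be in the block and let $U=I''+s\subset J$ be dyadic. Choose $s'\in\mathcal B$ with $|s-s'|\le\delta|I''|$. By (4.4) and (4.7),
$$G(U)=e_\xi(s')G(I'')+O(\eta^2\bar\rho).\tag{4.8}$$
Taking $\xi=0$ and averaging over $U\subset J$ gives $\langle\rho\rangle_{I''}=(1+O(\eta^2))\bar\rho$. Together with (4.6), this proves (i) for small $\eta_0$. It also gives
$$\langle fe_\xi\rangle_I=G(I)+O(\eta\bar\rho)\quad\text{throughout the block}.$$

Now let $I''\subset I'\subset I$ be in the block, with $|G(I)|>\eta\bar\rho$ and $|I'|\le\eta^2|I|$. If $U\subset I'$, the number $s'$ in (4.8) satisfies $|s'|\le2\eta^2|I|$. By (4.4) and (4.7),
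$$e_\xi(s')G(I)=G(I+s')+O(\eta^2\bar\rho)=G(I)+O(\eta^2\bar\rho).$$
Hence $|e_\xi(s')-1|\lesssim\eta$. Averaging (4.8) over $U\subset I'$ gives $|G(I')-G(I'')|\lesssim\eta\bar\rho$.

Descend through the intervals of the block that contain $x$. Before the first interval $I$ with $|G(I)|>\eta\bar\rho$, we have $|F_j^\xi|\lesssim\eta\bar\rho$. Starting from that $I$ there are at most $q$ intervals longer than $\eta^2|I|$. On the remaining intervals, $F_j^\xi$ oscillates by $O(\eta\bar\rho)$. For large $C_1$, each pair in (ii) must therefore contain one of the at most $q+1$ unit steps touching the middle part. This proves (ii). ∎

## 5. Proof of Theorem 1(a) for $\mathcal C$

Let $p\ge2$. Implicit constants now depend on $p$. We may take $K\ge[w]_{A_p}$ to be large in terms of $p$. Set
$$L=K^{1/(p-1)}\le K,\qquad\ell=\log K,\qquad a=\frac1{L\ell}.$$
Choose $r=p/(p-c_p/L)$. Then $r'\simeq L$, and (A) gives $\|M_r\|_{L^p(w)}\lesssim K^{1/(p-r)}\lesssim L$.

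### 5.1 A control function

Build $\mathcal Q\subset\mathcal D$ starting from $I_0$. The stopping children of $Q$ are the maximal $I\subset Q$ with $\langle f\rangle_I>4\langle f\rangle_Q$ or $\langle w\rangle_I>4\langle w\rangle_Q$. This family is sparse. Put $b_I=w(I)^{-1}\int h_Iw$ and
$$Z_Q=\sum_{I\text{ in the block of }Q}b_I^21_I,\qquad\mathcal A=\sum_{Q\in\mathcal Q}\langle f\rangle_Q(1_Q+Z_Q).$$
Apply Proposition 5 with $\Gamma=K^2$, so that $q\simeq\ell$, to each of the $O(\ell)$ powers of two $\eta\in[K^{-2},\eta_0]$. Define
$$\mathcal V^p=\ell\sum_\eta\eta^2\sum_{J\in\mathcal S_\eta}\langle f\rangle_J^p1_J,\qquad\Phi=\mathcal A+M_rf+a^{-1/p'}\mathcal V.$$

**Lemma 6.** $\|\Phi\|_{L^p(w)}\lesssim\big(K+K^{1/p}L\,\ell^{1+3/p}\big)\|f\|_{L^p(w)}$.

*Proof.* Under the normalized measure $w$, the half $I^\pm$ has conditional probability $(1\pm b_I)/2$. Also $\langle w\rangle_{I^\pm}=(1\pm b_I)\langle w\rangle_I$. Since $\frac12(\sqrt{1+b}+\sqrt{1-b})\le e^{-b^2/8}$, the sequence
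$$\langle w\rangle_{I_n}^{-1/2}\exp\Big(\frac18\sum_{j<n}b_{I_j}^2\Big)$$
is a supermartingale under $w$. Start it at $Q$ and stop it on leaving the block, where $\langle w\rangle_{I_n}\le8\langle w\rangle_Q$. This gives $\int_Qe^{Z_Q/8}w\le\sqrt8\,w(Q)$.

For $g\ge0$ and fixed $1<s<p'$, Hölder's inequality now gives
$$\int Z_Q\,gw\lesssim\int_Q\big(M^w(g^s)\big)^{1/s}w.$$
By duality and (C), $\|\mathcal A\|_{L^p(w)}\lesssim K\|f\|_{L^p(w)}$.

Next, the $A_p$ condition gives $\langle f\rangle_J^pw(J)\le Kf(J)\,(f(J)/\sigma(J))^{p-1}$. By (4.1), (2.2), Hölder's inequality and (A),
$$\int\mathcal V^pw\lesssim K\ell^4\int Mf\,\big(M^\sigma(f/\sigma)\big)^{p-1}\lesssim KL\ell^4\|f\|_{L^p(w)}^p.$$
Finally, $a^{-1/p'}(KL\ell^4)^{1/p}=K^{1/p}L\ell^{1+3/p}$. ∎

**Lemma 7.** Let $\Phi(x)\le1$. For every $\xi$ and every non-overlapping family of pairs $i<j$ with $|F_j^\xi(x)-F_i^\xi(x)|>a$,
$$\sum|F_j^\xi(x)-F_i^\xi(x)|^2\lesssim a.$$

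*Proof.* Consider one pair, with jump $\Delta=|F_j^\xi-F_i^\xi|$. Let $I^*$ be whichever of $I_i,I_j$ has the larger average of $f$, and call that average $y$. Then $a<\Delta\le2y\le2$. By (2.1), $\operatorname{ent}(I^*)\le r'\log(2/a)\le K^2$.

Choose a power of two $\eta$ with $2C_1\eta y<\Delta\le4C_1\eta y$. Then $K^{-2}\le\eta\le\eta_0$. Assign the pair to $(\eta,J)$, where $J\in\mathcal S_\eta$ is the top of the block containing $I^*$. By (i),
$$C_1\eta\langle f\rangle_J<\Delta\le8C_1\eta\langle f\rangle_J,\qquad\langle f\rangle_J>a/4.$$
At most two pairs assigned to $(\eta,J)$ have an endpoint outside the block. By (ii), there are at most $q+1$ others. Since $p\ge2$ and $\mathcal V(x)^p\le a^{p-1}$,
$$\sum\Delta^2\lesssim a^{2-p}\mathcal V(x)^p\le a.\qquad∎$$

Write $\alpha_j=\langle f\rangle_Q$ when $I_j$ is in the block of $Q\in\mathcal Q$, and put $m_j=\min(a,\alpha_j)$.

**Lemma 8.** Let $J\in\mathcal D$ have generation $k$. For $k\le j\le N$, let $c_j$ be a complex function constant on intervals of generation $j$. Let $\theta,v>0$. Outside a subset of $J$ of $w$-measure at most $4e^{-v}w(J)$,
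$$\max_{n\le N}\Big|\sum_{j=k}^nc_jh_j\Big|\le\theta\sum_{j=k}^N\frac{|c_j|^2}{m_j}+\frac{\mathcal A+2av}{\theta}.$$

*Proof.* First let the $c_j$ be real. Under $w$, the functions $h_j-b_{I_j}$ are martingale differences with conditional range of length $2$. By Hoeffding's lemma,
$$\exp\Big(\pm\frac\theta a\sum_{j=k}^nc_j(h_j-b_{I_j})-\frac{\theta^2}{2a^2}\sum_{j=k}^nc_j^2\Big)$$
is a supermartingale. So, outside $w$-measure $2e^{-v}w(J)$, for all $n$,
$$\Big|\sum_{j=k}^nc_j(h_j-b_{I_j})\Big|\le\frac\theta{2a}\sum_{j=k}^Nc_j^2+\frac{av}\theta.$$
Also
$$|c_jb_{I_j}|\le\frac{\theta c_j^2}{2m_j}+\frac{m_jb_{I_j}^2}{2\theta},\qquad m_j\le a,\qquad\sum_jm_jb_{I_j}^2\le\mathcal A.$$
Combine these estimates. For complex $c_j$, add the results for the real and imaginary parts. ∎

### 5.2 The local estimate

**Proposition 9.** There is $C_0=C_0(p)$ such that, for every $R\in\mathcal D$ of generation $k_0$ and every $t>0$,
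$$w\Big\{x\in R:\ \Phi\le t,\ \max_{\xi\in\Xi,\ n\le N}\Big|\sum_{k_0<j\le n}D_j^\xi h_j\Big|>C_0t\Big\}\lesssim\frac{w(R)}K.$$

*Proof.* Dividing $f$ by $t$ preserves the stated properties of $\mathcal Q$ and $\mathcal S_\eta$. So we may take $t=1$.

Let $\eta_*$ be the largest power of two not exceeding $K^{-16}$. For each power of two $\eta\le\eta_*$, take $\mathcal P_\eta$ from Lemma 4. By (2.2) and (B),
$$\sum_{(J,\lambda)\in\mathcal P_\eta}w(J)\lesssim KA_\eta w(R),\qquad\log A_\eta\lesssim L\log(1/\eta).\tag{5.1}$$
In Steps 1 and 2 we fix a selected pair $(J,\lambda)$, write $k$ for the generation of $J$, and drop the superscript $\lambda$.

**Step 1: selected frequencies at a level $\eta<\eta_*$.** Let $\chi_j=1$ if $I_j$ is good, $|F_j|\le3\eta$ and $|d_j|\le6\eta$. Let $\chi_j=0$ otherwise. These quantities depend only on $I=I_j$, so we also write $\chi_I,F_I,d_I$.

The function $\varphi(z)=\sqrt{\eta^2+|z|^2}$ is convex on $\mathbb C$, and its Hessian is $\gtrsim1/\eta$ on $\{|z|\le9\eta\}$. Hence
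$$\chi_I|d_I|^2\lesssim\eta\Big(\frac{\varphi(F_{I^+})+\varphi(F_{I^-})}2-\varphi(F_I)\Big).$$
Multiply by $|I|$ and sum over the good $I\subset I'$, for any $I'\in\mathcal D$. The right side telescopes, and $|F|\le2$ on halves of good intervals. So
$$\sum_{I\subset I'}\chi_I|d_I|^2|I|\lesssim\eta|I'|.$$
Thus the Haar series $\sum_{k<j\le N}\chi_{j-1}D_jh_j$ on $J$ has dyadic BMO norm $O(\sqrt\eta)$. By the John–Nirenberg inequality for its maximal partial sums, and by (B),
$$\max_{n\le N}\Big|\sum_{k<j\le n}\chi_{j-1}D_jh_j\Big|\le\eta^{1/4}\tag{5.2}$$
outside a subset of $J$ of $w$-measure $\lesssim\exp(-c\eta^{-1/4}/K)\,w(J)$.

We have $\eta^{-1/4}/K\ge\eta^{-3/16}$, while $\log(KA_\eta)\lesssim\eta^{-1/16}\log(1/\eta)$. By (5.1), all these exceptional sets together have $w$-measure $\lesssim\sum_{\eta<\eta_*}\eta\,w(R)\lesssim w(R)/K$.

**Step 2: selected frequencies at level $\eta_*$.** Put $v=\log(K^2A_{\eta_*})$, so that $av\lesssim1$. We apply Lemma 8 twice to each $(J,\lambda)\in\mathcal P_{\eta_*}$. By (5.1), the exceptional sets have total $w$-measure $\lesssim w(R)/K$. We show that at all other points of $J$ with $\Phi\le1$,
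$$\max_{n\le N}\Big|\sum_{k<j\le n}D_jh_j\Big|\lesssim1.\tag{5.3}$$

Define stopping times by $\nu_0=k$ and
$$\nu_{i+1}=\min\{j>\nu_i:\ I_j\in\mathcal Q,\ \text{or }|F_j-F_{\nu_i}|>a,\ \text{or }j=N+1\}.$$
We always have $|F_j|\le4\alpha_j$ and $|F_{j+1}|\le8\alpha_j$. So for $\nu_i\le j<\nu_{i+1}$ we have $m_j=m_{\nu_i}$ and $|F_j-F_{\nu_i}|\le8m_j$. Also
$$\Delta_i:=|F_{\nu_{i+1}}-F_{\nu_i}|\le12\alpha_{\nu_i}.$$
For such $j$,
$$|F_{j+1}-F_{\nu_i}|^2-|F_j-F_{\nu_i}|^2=|d_j|^2+2\operatorname{Re}\big(\overline{(F_j-F_{\nu_i})}\,d_j\big)h_j.$$
Divide by $m_j$ and sum. This gives
$$\Sigma:=\sum_{j=k}^N\frac{|d_j|^2}{m_j}=\sum_i\frac{\Delta_i^2}{m_{\nu_i}}-\sum_{j=k}^Nc_jh_j,\tag{5.4}$$
where $c_j$ is constant on intervals of generation $j$ and $|c_j|\le16|d_j|$.

The first sum on the right of (5.4) is $O(1)$:

- If $\Delta_i>a$, then $m_{\nu_i}\ge a/12$. These terms sum to $O(1)$ by Lemma 7.
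- If $\Delta_i\le a$, then $\Delta_i\le12m_{\nu_i}$, so the term is at most $144\alpha_{\nu_i}$. This case occurs at most once in each block of $\mathcal Q$. These terms sum to at most $144\mathcal A\le144$.

Lemma 8 with $\theta=2^{-9}$ bounds the last sum in (5.4) by $\Sigma/2+O(1)$. Hence $\Sigma\lesssim1$.

In (5.3), a term with $I_j\in\mathcal Q$ has $|D_j|\le4\alpha_{j-1}$. These terms contribute at most $4\mathcal A$. For the other terms $m_j=m_{j-1}$, so
$$\sum_{k<j\le N,\ I_j\notin\mathcal Q}\frac{|D_j|^2}{m_j}\le\Sigma.$$
Apply Lemma 8 again, with $\theta=1$, $c_k=0$ and $c_j=D_j1_{\{I_j\notin\mathcal Q\}}$ for $j>k$. This proves (5.3).

**Step 3: an arbitrary frequency.** Fix $x\in R$ outside all exceptional sets, with $\Phi(x)\le1$, and fix $\xi\in\Xi$. Every $I_j(x)$ is good. Let $\tau_\eta$ be the first $j\ge k_0$ with $|F_j^\xi|>\eta$, or $\infty$ if there is none.

Split the indices $k_0<j\le n$ into the stretches $[\tau_\eta,\tau_{2\eta})$ for $\eta<\eta_*$, and the final stretch $[\tau_{\eta_*},\infty)$. For indices in none of these, $D_j^\xi=0$.

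For a nonempty stretch of level $\eta$, Lemma 4 gives $(J,\lambda)\in\mathcal P_\eta$ with $I_{\tau_\eta}\subset J$ and $|\xi-\lambda||I_{\tau_\eta}|\le A_\eta$. Put
$$z=e_{\xi-\lambda}(x),\qquad n_\eta=\lceil\log_2(8A_\eta/\eta)\rceil\lesssim L\log(1/\eta).$$
For $j\ge\tau_\eta+n_\eta$,
$$|F_j^\xi-zF_j^\lambda|\le2\pi|\xi-\lambda||I_j|\le\eta\,2^{\tau_\eta+n_\eta-j}.\tag{5.5}$$
So for $j>\tau_\eta+n_\eta$ we may replace $D_j^\xi$ by $zD_j^\lambda$, with total error $O(\eta)$.

Suppose $\eta<\eta_*$. Throughout the stretch, $|F_j^\xi|,|F_{j-1}^\xi|\le2\eta$. The terms with $j\le\tau_\eta+n_\eta$ therefore contribute $O(\eta n_\eta)$. For the other terms, (5.5) shows that $\chi_{j-1}=1$ for the frequency $\lambda$, so (5.2) applies. All these stretches together contribute
$$\lesssim\sum_{\eta<\eta_*}(\eta n_\eta+\eta^{1/4})\lesssim1.$$

In the final stretch there are $O(1/a)$ terms with $j\le\tau_{\eta_*}+n_{\eta_*}$. By Lemma 7, their absolute values sum to at most
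$$O(1)+a^{-1}\sum_{|D_j^\xi|>a}|D_j^\xi|^2\lesssim1.$$
The remaining terms contribute $O(1)$ by (5.5) and (5.3). ∎

### 5.3 Conclusion

Let $\mathcal T=\max_{\xi\in\Xi,\ n\le N}|X_n(fe_\xi)|$, a bounded function on $I_0$. For $x\in\{\mathcal T>t\}$, let $n$ be the first index with $\max_\xi|X_n(fe_\xi)(x)|>t$, and put $R=I_{n+1}(x)$. Since $X_1,\dots,X_n$ are constant on $R$, these intervals partition $\{\mathcal T>t\}$.

We have $|D_j^\xi|\le Mf\le\Phi$. So on $R\cap\{\Phi\le t\}$, the partial sums of index at most $n+1$ are bounded by $3t$. Proposition 9 gives
$$w\{\mathcal T>(C_0+3)t\}\le\frac{C_p}K\,w\{\mathcal T>t\}+w\{\Phi>t\}.$$
Integrate against $t^{p-1}dt$. Since $K$ is large, the first term on the right can be absorbed. Thus $\|\mathcal T\|_{L^p(w)}\lesssim\|\Phi\|_{L^p(w)}$, and Lemma 6 finishes the proof. ∎

## 6. The Walsh case and general phases

**Proof of Theorem 1 for $\mathcal W$.** Take $I_0=[0,1)$. For an integer $\xi=\sum_j\xi_j2^j\ge0$, replace $e_\xi$ by the Walsh function $W_\xi=\prod_j(-h_j)^{\xi_j}$. Paley's identity says
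$$\sum_{m<\xi}\langle f,W_m\rangle W_m=W_\xi\sum_{j\ge1}\xi_{j-1}D_j^\xi.$$
So we replace each term $D_j^\xi h_j$ by $\xi_{j-1}D_j^\xi$.

On an interval of generation $k$, the functions $W_\xi$ and $W_\lambda$ are proportional if $\xi_j=\lambda_j$ for all $j\ge k$, and orthogonal otherwise. In Lemma 4, replace the condition $|\xi-\lambda||I|\le A$ by proportionality on $I$. The left sides of (3.1) and (5.5) then vanish, with $z=\pm1$, and the relevant digits of $\xi$ and $\lambda$ agree.

In Step 1 of Proposition 9, the coefficient of $h_j$ becomes $\lambda_j\chi_jd_j$, which obeys the same BMO bound. In Step 2 the bound on $\Sigma$ is unchanged, and the second application of Lemma 8 uses $c_j=\lambda_jd_j$.

It remains to prove Proposition 5. Use Walsh functions in the models. Let $P(I)$ be the order of the group generated by $W_{\lambda_1},\dots,W_{\lambda_d}$, modulo proportionality on $I$. This is a power of two. It is non-decreasing in $|I|$ and at most doubles when a frequency is appended. Therefore (4.1), (4.3) and (4.6) follow as before, and $P(J_0)<2P(I)$ forces $P(J_0)=P(I)$.

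The model lies in the linear span of that group. So on $J_0$ we can write $\rho=\sum_\mu c_\mu W_\mu$, with the $W_\mu$ pairwise non-proportional on $J_0$, and hence on every $I$ in the block.

It follows that $\langle\rho\rangle_I$ is constant on the block. Along the intervals of the block containing $x$, at most one $\mu$ contributes to $\langle\rho W_\xi\rangle_I$. That average is therefore zero up to some generation and constant afterwards. With (4.6), this gives (i) and (ii). ∎

**Proof of Theorem 3.** Replace the $e_\xi$ by the functions $e^{2\pi i\phi}$, $\phi\in\mathcal F$. In Lemma 4, call two phases close on $I$ when their difference has oscillation at most $(\pi CA)^{1/\gamma}$ there. The first hypothesis gives (3.1). The second gives (5.5), with ratio $2^{-\gamma}$ in place of $2^{-1}$ and with some $n_\eta\lesssim L\log(1/\eta)$.

In $\Phi$, replace $a^{-1/p'}\mathcal V$ by $2a^{-1}Mf$. Where $\Phi\le1$, all the local coefficients have modulus at most $a/2$. Lemma 7 is then vacuous, so Proposition 5 is not needed. The rest of Section 5 is unchanged, and
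$$\|\Phi\|_{L^p(w)}\lesssim(K+L^2\ell)\|f\|_{L^p(w)}.\qquad∎$$

## 7. Proof of Theorem 2

By (D) it suffices to take $p=2$. Let $K=[w]_{A_2}$ and let $\Xi$ be a finite subset of the lacunary set.

**Step 1: replacing the characters.** Put $\beta_I=\langle fh_I\rangle_I/\langle f\rangle_I\in[-1,1]$ and
$$u_\xi=\sum_I\beta_I\langle e_\xi h_I\rangle_I1_I.$$
In this step, sums run over dyadic subintervals of $I_0$ of all generations. We have
$$|\langle e_\xi h_I\rangle_I|\lesssim\min\big(|\xi||I|,(|\xi||I|)^{-1}\big).$$
The right side has bounded sum over $I\ni x$. By lacunarity, it also has bounded sum over $\xi\in\Xi$. In particular $|u_\xi|\lesssim1$.

On $R\in\mathcal D$, the terms with $I\supsetneq R$ add up to a constant $c_{\xi,R}$. By Cauchy–Schwarz,
$$\sum_\xi\int_R|u_\xi-c_{\xi,R}|^2f\lesssim\sum_{I\subset R}\beta_I^2f(I)\le2f(R)\operatorname{ent}(R)\lesssim\int_RMf.\tag{7.1}$$
The middle inequality follows by telescoping $\langle f\rangle_I\log\langle f\rangle_I$, using
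$$(1+\beta)\log(1+\beta)+(1-\beta)\log(1-\beta)\ge\beta^2.$$

Parseval's identity for the Haar system on $I$ gives $\langle f(e_\xi-u_\xi)\rangle_I=\zeta_I\langle f\rangle_I$, where
$$\zeta_I=\langle e_\xi\rangle_I-\sum_{I'\supsetneq I}\beta_{I'}\langle e_\xi h_{I'}\rangle_{I'}.$$
Here $|\zeta_{I^\pm}-\zeta_I|\le2|\langle e_\xi h_I\rangle_I|$. So the sequence $\zeta_{I_j(x)}$ has size and total variation $O(1)$. Summation by parts gives
$$|X_N(fe_\xi)-X_N(fu_\xi)|\lesssim Mf+\max_{n\le N}|X_n(f)|.\tag{7.2}$$

**Step 2: stopping.** By duality and density, we test against a function $g$ lying between two positive constants on $I_0$. Build $\mathcal Q$ as in §5.1, with $g$ in place of $w$. By (C),
$$\Lambda:=\sum_{Q\in\mathcal Q}\langle f\rangle_Q\langle g\rangle_Q|Q|\lesssim K\|f\|_{L^2(w)}\|g\|_{L^2(\sigma)}.$$

The *leaves* of $Q$ are its stopping children and the intervals of generation $N+1$ in its block. They partition $Q$. Let $\mathbb E_Q$ denote averaging over the leaves, extended by zero off $Q$. Then $\mathbb E_Qf\le8\langle f\rangle_Q$ and $\mathbb E_Qg\le8\langle g\rangle_Q$.

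If $|F|\lesssim f$, the terms of $X_n(F)$ with $I_j\in\mathcal Q$ have absolute sum $\lesssim\sum_Q\langle f\rangle_Q1_Q$. Tested against $g$, this bound contributes $O(\Lambda)$.

Let $X_Q(F)$ be the sum of the terms of $X_N(F)$ with $I_j\ne Q$ in the block of $Q$. It is constant on the leaves, and $\|X_Q(F)\|_2\le\|\mathbb E_QF\|_2$ by orthogonality. So $B_Q(F,G)=\int X_Q(F)G$ satisfies
$$|B_Q(F,G)|\le\|\mathbb E_QF\|_2\|\mathbb E_QG\|_2.\tag{7.3}$$
By Doob's inequality, the maximal partial sums of $X_Q(f)$ obey the same estimate up to a factor $2$. Hence $\int\max_n|X_n(f)|\,g\lesssim\Lambda$. Together with (A), this disposes of the right side of (7.2).

After linearizing the maximum over $\xi$, it remains to bound
$$\sum_Q\sum_\xi B_Q(fu_\xi,gv_\xi),\qquad\text{where }\sum_\xi|v_\xi|\le1\text{ pointwise}.$$

**Step 3: orthogonality on both sides.** Put
$$U_\xi(I)=\frac1{f(I)}\int_Ifu_\xi,\qquad V_\xi(I)=\frac1{g(I)}\int_Igv_\xi.$$
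For fixed $Q$, write $u_\xi'=u_\xi-U_\xi(Q)$ and $v_\xi'=v_\xi-V_\xi(Q)$. Then
$$\sum_\xi B_Q(fu_\xi,gv_\xi)=B_Q\Big(f,\ g\sum_\xi U_\xi(Q)v_\xi\Big)+B_Q\Big(f\sum_\xi V_\xi(Q)u_\xi',\ g\Big)+\sum_\xi B_Q(fu_\xi',gv_\xi').$$
The inner sums in the first two terms are $O(1)$ pointwise. By (7.3), these terms sum over $Q$ to $O(\Lambda)$.

By (7.3) and Cauchy–Schwarz, the third term has modulus at most $8(\langle f\rangle_Q\langle g\rangle_Qx_Qy_Q)^{1/2}$, where
$$x_Q=\sum_\xi\sum_{I\text{ leaf of }Q}f(I)|U_\xi(I)-U_\xi(Q)|^2,\qquad y_Q=\sum_\xi\sum_{I\text{ leaf of }Q}g(I)|V_\xi(I)-V_\xi(Q)|^2.$$
Martingale differences are orthogonal in $L^2(f\,dx)$ and in $L^2(g\,dx)$. With (7.1) and $\sum_\xi|v_\xi|^2\le1$, this gives
$$\sum_{Q\subset R}x_Q\lesssim\int_RMf,\qquad\sum_{Q\subset R}y_Q\le g(R).$$
The $A_2$ condition gives $\langle f\rangle_Q\langle g\rangle_Q\le K\frac{f(Q)}{\sigma(Q)}\frac{g(Q)}{w(Q)}$. By Cauchy–Schwarz, (2.2) and (A), the third terms sum to
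$$\lesssim K^{1/2}\Big(\int Mf\,M^\sigma(f/\sigma)\Big)^{1/2}\Big(\int g\,M^w(g/w)\Big)^{1/2}\lesssim K\|f\|_{L^2(w)}\|g\|_{L^2(\sigma)}.\qquad∎$$

## References

[B] S. Buckley, *Estimates for operator norms on weighted spaces and reverse Jensen inequalities*, Trans. Amer. Math. Soc. 340 (1993).

[C] L. Carleson, *On convergence and growth of partial sums of Fourier series*, Acta Math. 116 (1966).

[Ch] M.-C. Chang, *A polynomial bound in Freiman's theorem*, Duke Math. J. 113 (2002).

[CMP] D. Cruz-Uribe, J. M. Martell, C. Pérez, *Sharp weighted estimates for classical operators*, Adv. Math. 229 (2012).

[CWW] S.-Y. A. Chang, J. M. Wilson, T. Wolff, *Some weighted norm inequalities concerning the Schrödinger operators*, Comment. Math. Helv. 60 (1985).

[D] J. Duoandikoetxea, *Extrapolation of weights revisited: new proofs and sharp bounds*, J. Funct. Anal. 260 (2011).

[DF] F. Di Plinio, A. Fragkos, *The weak-type Carleson theorem via wave packet estimates*, arXiv:2204.08051.

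[DL] F. Di Plinio, A. K. Lerner, *On weighted norm inequalities for the Carleson and Walsh-Carleson operators*, arXiv:1312.0833.

[HPR] T. Hytönen, C. Pérez, E. Rela, *Sharp reverse Hölder property for $A_\infty$ weights on spaces of homogeneous type*, J. Funct. Anal. 263 (2012).

[Hy] T. Hytönen, *On Petermichl's dyadic shift and the Hilbert transform*, C. R. Math. Acad. Sci. Paris 346 (2008).

[L1] V. Lie, *The pointwise convergence of Fourier series (II). Strong $L^1$ case for the lacunary Carleson operator*, arXiv:1902.03630.

[L2] V. Lie, *The polynomial Carleson operator*, Ann. of Math. 192 (2020).

[Le] J. R. Lee, *Covering the large spectrum and generalized Riesz products*, SIAM J. Discrete Math. 31 (2017).

[O] OpenAI, *Almost-everywhere Fourier convergence in $L\log L$*, preprint (2026).

[P] S. Petermichl, *Dyadic shifts and a logarithmic estimate for Hankel operators with matrix symbol*, C. R. Acad. Sci. Paris 330 (2000).

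[S] E. M. Stein, *Note on the class $L\log L$*, Studia Math. 32 (1969).

[Z] P. Zorin-Kranich, *Maximal polynomial modulations of singular integrals*, Adv. Math. 386 (2021).
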